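# Thick damping: Schrödinger observability, polynomial decay, and a sharp criterion for global quasilinear waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bounded function $b\ge0$ on $\mathbb R^d$ is thick if its integrals over all balls of some fixed radius are bounded away from zero. We show that every smooth thick damping gives global small solutions, with diffusive decay, for a class of quadratic quasilinear wave systems without null condition. Neither geometric control nor periodicity is assumed. For scalar damping and $d\le4$, thickness is also necessary. The proof rests on a new theorem, valid in every dimension: the free Schrödinger equation is observable in any time from every uniformly continuous thick weight. We also prove that a bounded measurable damping gives polynomial energy decay if and only if it is thick. These two results answer two questions of Green and Kleinhenz.

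## 1. Introduction

Write $\Box=\partial_t^2-\Delta$ and $U(t)=e^{it\Delta}$, and let $\|\cdot\|$ be the $L^2(\mathbb R^d)$ norm. Following Watanabe [W], consider the system
$$
\Box u+B(x)\partial_tu=N[u,u],\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\tag{1.1}
$$
for $u:[0,\infty)\times\mathbb R^d\to\mathbb R^\ell$. The matrix $B(x)$ is symmetric, nonnegative, and bounded with all its derivatives. With summation over repeated indices,
$$
N[u,v]^i=N^{ijk}_{pqr}\,\partial_p(\partial_qu^j\,\partial_rv^k),\qquad N^{ijk}_{pqr}=N^{jik}_{qpr}=N^{ikj}_{prq}\in\mathbb R,
$$
where $p,q,r$ are spatial indices. The *null condition* says that $N^{ijk}_{pqr}\theta_p\theta_q\theta_r=0$ for all $i,j,k$ and all $\theta\in\mathbb R^d$. Without it, small undamped solutions can blow up [J]. We ask which dampings can replace it.

**Definition.** A function $0\le b\in L^\infty(\mathbb R^d)$ is *thick* if, for some $R>0$,
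$$\inf_{y\in\mathbb R^d}\int_{|x|<R}b(x+y)\,dx>0 .$$

For example, one may place a copy of a fixed small bump anywhere in each unit cube. For $d\ge2$, a thick damping can vanish on many entire lines, so the geometric control condition (GCC) can fail.

### Earlier results

*Quasilinear waves.* Global existence for constant damping goes back to Matsumura [M]. Watanabe [W], building on work of Nakao and Ikehata [N, I], proved it for (1.1) when $B\ge b_0I$ outside a compact set, with $b_0>0$. For the one-dimensional Euler equations, global existence is known for integrable perturbations of a positive constant damping, and blow-up is known for integrable damping; see the account in [S].

*Linear waves.* For the damped Klein–Gordon equation, Burq and Joly [BJ] proved exponential decay under GCC. They proved logarithmic decay when the damping is bounded below on a relatively dense family of equal balls. Wunsch [Wu] obtained energy decay $t^{-1}$ when it is bounded below on a periodic open set.

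*Schrödinger observability.* Thickness is necessary, and for $d=1$ it is sufficient [HWW, MP]. For $d\ge2$, known sufficient conditions include:

- periodic open sets [Wu, T];
- thickness on scales that shrink at infinity [LY];
- GCC and the "comb GCC" of Green and Kleinhenz [GK].

Question 1 of [GK] asks whether every uniformly continuous thick weight observes the Schrödinger equation. Question 2 asks whether thick damping gives polynomial decay. We answer both affirmatively.

### New results

For a function $a(t,x)$ and $z=(y,\eta)\in\mathbb R^{2d}$, put $a^z(t,x)=a(t,x+y+2t\eta)$. The *tube condition* is
$$
\inf_{z\in\mathbb R^{2d}}\int_0^T\!\!\int_{|x|<R}a^z\,dx\,dt>0\quad\text{for some }R>0.\tag{1.2}
$$
If $a$ does not depend on $t$, this is exactly thickness, for any $T$.

**Theorem A.** *Let $d\ge1$, $T>0$, and $0\le a\in L^\infty((0,T)\times\mathbb R^d)$.*

*(i) Suppose $a$ is uniformly continuous in $x$, uniformly in $t$. Then (1.2) holds if and only if there is $C$ such that*
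$$
\|f\|^2\le C\int_0^T\!\!\int a\,|U(t)f|^2\,dx\,dt\qquad\text{for all }f\in L^2(\mathbb R^d).\tag{1.3}
$$

*(ii) Suppose $a$ is only measurable and satisfies (1.2). Then there is $n$ such that (1.3) holds with $C=\lambda^{2n}$ whenever $\lambda\ge2$ and $\hat f$ is supported in $\{|\xi|\le\lambda\}$.*

**Theorem B.** *Let $d\ge1$, $m\ge0$ and $0\le b\in L^\infty(\mathbb R^d)$. For solutions of $\Box u+mu+b\,\partial_tu=0$, set $E=\frac12(\|\partial_tu\|^2+\|\nabla u\|^2+m\|u\|^2)$. There exist $C,\gamma>0$ such that*
$$
E(t)\le C(1+t)^{-\gamma}\,\|(u_0,u_1)\|^2_{H^2\times H^1}\tag{1.4}
$$
*for all data if and only if $b$ is thick. If $b$ dominates a uniformly continuous thick function, one can take $\gamma=1$.*

Thus, for the flat Laplacian, Wunsch's periodic rate holds under the hypothesis for which [BJ] gives a logarithmic rate. For $m=0$, the exponent $\gamma=1$ is optimal even for constant damping.

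Let $b_-(x)$ and $b_+(x)$ be the smallest and largest eigenvalues of $B(x)$.

**Theorem C.** *Let $d\ge1$ and $L=\lfloor d/2\rfloor+9$, and suppose $b_-$ is thick. For every $N$ there are $\varepsilon_0,C>0$ with the following property. If $\varepsilon=\|u_0\|_{H^L}+\|u_1\|_{H^{L-1}}\le\varepsilon_0$, then (1.1) has a unique global solution in $\bigcap_{j=0}^LC^j([0,\infty);H^{L-j})$, and*
$$
\|u\|_{H^L}+\|\partial_tu\|_{H^{L-1}}+t^{1/2}\|\nabla u\|+t\big(\|\partial_tu\|+\|\nabla^2u\|\big)+t^{3/2}\|\nabla\partial_tu\|\le C\varepsilon .\tag{1.5}
$$

**Theorem D.** *Let $d\le4$, and suppose $b_+$ is not thick. Fix any $s,\varepsilon,\Lambda>0$.*

*(i) For $N[u,u]^i=\partial_1\big((\partial_1u^i)^2\big)$, there are $C_c^\infty$ data of $H^s\times H^s$ norm less than $\varepsilon$ for which (1.1) has no global $C^2$ solution.*

*(ii) For every $N$ violating the null condition, there are such data for which (1.1) has no global $C^2$ solution with $\sup|\nabla^2u|\le\Lambda$.*

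Consequently, for $B=b(x)I$ and $d\le4$, **all systems (1.1) have global solutions for small smooth data if and only if $b$ is thick**. For each individual $N$ violating the null condition, the zero solution is stable in $H^L\times H^{L-1}$ if and only if $b$ is thick.

**Scope.** We do not decide whether the loss in Theorem A(ii) can be removed. The constants in Theorem A come from compactness. Theorem C uses six more derivatives than [W], and we do not claim that $L$ is optimal.

**Method.** An averaging argument locates a point of phase space near which a badly observed solution is badly observed relative to its own size. A Galilean transformation moves this point to the origin and preserves (1.2). Analyticity in time then connects the solution to the heat flow, which is analytic in space.

The first step is in the spirit of Beurling's method of weak limits and its phase-space version in [GOR]. A weighted choice of spatial centres also appears in the one-dimensional work [CLL]. The passage from observability to resolvent estimates is standard [Mi]. Theorem D(i) uses the exponential test functions familiar from [Si].

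## 2. Proof of Theorem A

We may assume $0\le a\le1$. Pairings $\langle\cdot,\cdot\rangle$ are linear in the first argument.

### 2.1. Choosing a point in phase space

For $z=(y,\eta)$, let $\pi(z)f(x)=e^{i\eta\cdot x}f(x-y)$. Then $\pi(z)\pi(w)$ equals $\pi(z+w)$ up to a unimodular constant. Galilean invariance reads
$$
U(t)\pi(y,\eta)=e^{-it|\eta|^2}\pi(y+2t\eta,\eta)U(t).
$$
It follows that
$$
\pi(z)^{-1}\,U(-t)a(t)U(t)\,\pi(z)=U(-t)a^z(t)U(t).\tag{2.1}
$$

Fix a Schwartz function $g$ with $\operatorname{supp}\hat g\subset\{|\xi|\le1\}$ and $\|g\|^2=(2\pi)^{-d}$. By Plancherel's theorem, $Vf(z)=\langle f,\pi(z)g\rangle$ defines an isometry from $L^2(\mathbb R^d)$ into $L^2(\mathbb R^{2d})$. It maps $\mathcal S(\mathbb R^d)$ continuously into $\mathcal S(\mathbb R^{2d})$.

Let $\nu(w)=c(1+|w|)^{-2d-1}$, normalized by $\int\nu=1$, and put
$$
\|f\|_*^2=\int\nu|Vf|^2\,dw,\qquad p(\varphi)^2=\int\nu^{-1}|V\varphi|^2\,dw .
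$$
Then $p$ is a continuous seminorm on $\mathcal S$. Also $|V(\pi(z)^{-1}f)(w)|=|Vf(z+w)|$. Cauchy–Schwarz and Fubini therefore give
$$
|\langle f,\varphi\rangle|\le\|f\|_*\,p(\varphi),\qquad \int\|\pi(z)^{-1}f\|_*^2\,dz=\|f\|^2 .\tag{2.2}
$$
Define
$$
\mathcal K=\{h\in\mathcal S':\ \langle h,g\rangle=1,\ \ |\langle h,\varphi\rangle|\le2p(\varphi)\text{ for all }\varphi\in\mathcal S\}.
$$

**Lemma 1.** *Let $\|f\|=1$ and $\int_0^T\!\int a|U(t)f|^2\le\epsilon^2$, where $\epsilon>0$. Then there are $z\in\mathbb R^{2d}$ and a scalar multiple $h$ of $\pi(z)^{-1}f$ such that $h\in\mathcal K$ and*
$$
\Big|\int_0^T\langle a^z(t)U(t)h,\varphi(t)\rangle\,dt\Big|\le2\epsilon\sqrt T\,\sup_{0\le t\le T}p\big(U(-t)\varphi(t)\big)\tag{2.3}
$$
*for all $\varphi\in C([0,T];\mathcal S)$.*

*Proof.* Put $f^z=\pi(z)^{-1}f$ and
$$
J(z)=\|f^z\|_*^2+\epsilon^{-2}\int_0^T\|U(-t)a^z(t)U(t)f^z\|_*^2\,dt .
$$
By (2.1), (2.2) and $a^2\le a$,
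$$
\int J\,dz=1+\epsilon^{-2}\int_0^T\|a(t)U(t)f\|^2dt\le2<4=4\int|\langle f^z,g\rangle|^2\,dz .
$$
Hence $J(z)<4|\langle f^z,g\rangle|^2$ for some $z$. Set $h=f^z/\langle f^z,g\rangle$. Then $\|h\|_*\le2$ and
$$\int_0^T\|U(-t)a^z(t)U(t)h\|_*^2\,dt\le4\epsilon^2.$$
Both conclusions follow from the first part of (2.2). ∎

We need three further facts.

**Compactness.** The set $\mathcal K$ is closed and equicontinuous. The space $\mathcal S$ is separable, and its bounded sets are precompact. Thus every sequence in $\mathcal K$ has a subsequence that converges to an element of $\mathcal K$, uniformly on bounded subsets of $\mathcal S$.

**Heat flow.** For $h\in\mathcal K$, the function $e^\Delta h$ is real analytic. It is not identically zero, because $e^{-|\xi|^2}\hat h\ne0$. So its zero set has measure zero. Convergence in $\mathcal K$ implies locally uniform convergence of $e^\Delta h$. By compactness, for each $R$,
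$$
\lim_{\delta\to0}\ \sup_{h\in\mathcal K}\big|\{|x|<R:\ |e^\Delta h(x)|<\delta\}\big|=0 .\tag{2.4}
$$

**The Poisson inequality.** Suppose $\Phi$ is holomorphic in $\operatorname{Im}\zeta<0$, continuous up to the real line, and satisfies $|\Phi|\le1$. Then
$$
\log|\Phi(-i)|\le\frac1\pi\int_{\mathbb R}\frac{\log|\Phi(t)|}{1+t^2}\,dt .\tag{2.5}
$$

### 2.2. Proof of (i)

Suppose first that (1.3) holds. Taking $f=\pi(z)g$ gives
$$\|g\|^2\le C\int_0^T\!\!\int a^z|U(t)g|^2 .$$
For large $R$, the region $|x|\ge R$ contributes at most $\|g\|^2/2$ to the right side, uniformly in $z$. Since $U(t)g$ is bounded, (1.2) follows.

Now assume (1.2). Mollifying $(a-\delta)_+$ in $x$ at a small enough scale gives a function $\tilde a\ge0$ with $a-2\delta\le\tilde a\le a$. For small $\delta$ it still satisfies (1.2). We may therefore assume that all $x$-derivatives of $a$ are bounded.

If (1.3) fails, Lemma 1 gives points $z_j$ and elements $h_j\in\mathcal K$ satisfying (2.3) with $\epsilon_j\to0$. Pass to a subsequence such that $h_j\to h\in\mathcal K$ and $a_j:=a^{z_j}\to a_\infty$ weak-$*$ in $L^\infty$. All $x$-derivatives then converge weak-$*$ too. In particular $a_\infty(t,\cdot)$ is smooth for almost every $t$. Moreover $a_\infty\ge0$, and $a_\infty\not\equiv0$ by (1.2).

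*The limit equation.* Put $u(t)=U(t)h$, and fix $\varphi\in C_c^\infty((0,T)\times\mathbb R^d)$. The functions $U(-t)(a_j\varphi)(t)$ form a bounded subset of $\mathcal S$. We may therefore replace $h_j$ by $h$ in (2.3), with an error tending to zero:
$$
\int_0^T\langle u(t),(a_j\varphi)(t)\rangle\,dt\to0 .
$$
Choose $\chi\in C_c^\infty(\mathbb R^d)$ with $\chi\varphi=\varphi$. The bound defining $\mathcal K$ shows that $\chi u\in L^\infty(0,T;H^{-k})$ for some $k$. Also $a_j\varphi\rightharpoonup a_\infty\varphi$ in $L^2(0,T;H^k)$. Hence
$$\int_0^T\langle u(t),(a_\infty\varphi)(t)\rangle\,dt=0.$$
Take $\varphi=\theta(t)\psi(x)$, with $\psi$ in a countable dense family of test functions. We obtain $a_\infty(t)u(t)=0$ for almost every $t$.

For a set of times of positive measure, $a_\infty(t,\cdot)$ is positive on some open ball with rational centre and radius. There are only countably many such balls. So there is a single open ball $O$ such that $u(t)|_O=0$ for a set of times of positive measure.

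*Unique continuation.* For $\psi\in C_c^\infty(O)$, consider
$$F(\zeta)=\langle e^{i\zeta\Delta}h,\psi\rangle,\qquad\operatorname{Im}\zeta\le0 .$$
This function is continuous, and holomorphic in the open half-plane. Since $|e^{-i\zeta|\xi|^2}|\le1$ there and $h$ is tempered, $|F(\zeta)|\le C|\zeta-i|^k$ for some $C$ and some integer $k$.

The function $F$ vanishes on a real set of positive measure. Applying (2.5) to $F(\zeta)/(C(\zeta-i)^k)$ gives $F(-i)=0$. Thus $e^\Delta h=0$ on $O$, which is impossible for $h\in\mathcal K$. ∎

### 2.3. Proof of (ii)

Constants here may depend on $a$ and $T$, but not on $f$ or $\lambda\ge2$. Let $\|f\|=1$ and $\operatorname{supp}\hat f\subset\{|\xi|\le\lambda\}$, and let $\epsilon,z,h$ be as in Lemma 1. We must show that $\epsilon\ge\lambda^{-C}$.

The support of $\hat h$ lies in a ball of radius $\lambda$. It meets the unit ball, because $\langle h,g\rangle\neq0$. Hence it lies in $\{|\xi|\le3\lambda\}$.

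Thus $u(\zeta,\cdot)=e^{i\zeta\Delta}h$ is the convolution of $h$ with the kernel of the multiplier $\chi(\xi/\lambda)e^{-i\zeta|\xi|^2}$, where $\chi\in C_c^\infty$ equals $1$ on $|\xi|\le3$. Every Schwartz seminorm of this kernel grows at most polynomially in $\lambda$ and $|\zeta|$, for $\operatorname{Im}\zeta\le0$. Let $R$ be as in (1.2). Since $h\in\mathcal K$, there is an integer $k$ such that
$$
|\partial_x^\alpha u(\zeta,x)|\le C_\alpha\lambda^{k+|\alpha|}|\zeta-i|^k\qquad(|x|\le R+1,\ \operatorname{Im}\zeta\le0).\tag{2.6}
$$

*Upper bound.* Take $0\le\psi\in C_c^\infty(\{|x|<R+1\})$ equal to $1$ for $|x|\le R$. Using $\varphi=\psi u$ in (2.3), together with (2.6), gives
$$
I:=\int_0^T\!\!\int_{|x|<R}a^z|u|^2\le\epsilon\lambda^{C}.\tag{2.7}
$$

*Lower bound.* Put $A(x)=\int_0^Ta^z(t,x)\,dt\le T$. By (1.2) and (2.4), there are constants $c,\delta>0$ and a set $G\subset\{|x|<R\}$ with $|G|\ge c$ on which
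$$A(x)\ge c,\qquad |u(-i,x)|=|e^\Delta h(x)|\ge\delta .$$
Fix $x\in G$. Let $\Phi(\zeta)=u(\zeta,x)/(C_0\lambda^k(\zeta-i)^k)$, with $C_0\ge1$ as in (2.6). Since $\log|\Phi|\le0$ and $0\le a^z\le1$, inequality (2.5) gives
$$
\int_0^Ta^z(t,x)\log|\Phi(t)|\,dt\ge\pi(1+T^2)\log|\Phi(-i)|\ge-C\log\lambda .
$$
Apply Jensen's inequality to the probability measure $a^z(t,x)\,dt/A(x)$. As $|u|\ge|\Phi|$,
$$
\int_0^Ta^z(t,x)|u(t,x)|^2\,dt\ge c\,\lambda^{-2C/c}.
$$
Integrating over $G$ gives $I\ge\lambda^{-C'}$. Together with (2.7), this proves (ii). ∎

## 3. Linear damped waves

**Lemma 2.** *Let $b$ be thick and $m\ge0$. Then*
$$
\|f\|\lesssim\|\sqrt b\,f\|+\|\nabla f\|\qquad(f\in H^1).\tag{3.1}
$$
*There is also an integer $n\ge0$ such that, with all norms taken in $L^2(\mathbb R^{1+d})$,*
$$
\|w\|\lesssim\sum_{j=0}^n\Big(\|\partial_t^j(\Box+m)w\|+\|\partial_t^j(\sqrt b\,w)\|\Big)\qquad(w\in L^2(\mathbb R^{1+d})).\tag{3.2}
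$$
*If $b$ dominates a uniformly continuous thick function, one can take $n=0$.*

*Proof.* Let $Q$ be any ball with the radius in the definition of thickness, and let $f_Q$ be the mean of $f$ on $Q$. Thickness and Poincaré's inequality give
$$|f_Q|^2\lesssim\int_Qb|f_Q|^2\lesssim\int_Q\big(b|f|^2+|\nabla f|^2\big).$$
The same bound then holds for $\int_Q|f|^2$. Integrating over the centre of $Q$ proves (3.1).

For $\mu\in\mathbb R$ and $f\in H^2$, Plancherel's theorem gives
$$\|U(t)f-e^{-it\mu}f\|\le |t|\,\|(\Delta+\mu)f\|.$$
Split $f=f'+f''$ into frequencies below and above $\lambda=2+2|\mu|^{1/2}$. Then $\|f''\|\le\|(\Delta+\mu)f\|$. Applying Theorem A(ii) to $f'$, with $T=1$, yields
$$
\|f\|\lesssim(1+|\mu|)^{n/2}\big(\|(\Delta+\mu)f\|+\|\sqrt b\,f\|\big).
$$
Under the additional hypothesis, Theorem A(i) gives this with $n=0$. To obtain (3.2), apply the estimate to the time Fourier transform $\hat w(\tau,\cdot)$ with $\mu=\tau^2-m$, square, and integrate in $\tau$. ∎

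**Proof of Theorem B.** We may take $u$ real. The equation generates a strongly continuous semigroup $e^{t\mathcal A}$ on $H^1\times L^2$, with $D(\mathcal A)=H^2\times H^1$. Its energy satisfies $E'=-\|\sqrt b\,\partial_tu\|^2$.

Let $b$ be thick, and take $n$ from Lemma 2. First suppose that $\mathbf u=(u_0,u_1)$ lies in $D(\mathcal A^{n+1})$, with graph norm $H$. The energy identities for the time derivatives give
$$
\sup_t\|\partial_t^ku\|^2+\int_0^\infty\|\sqrt b\,\partial_t^ku\|^2dt\lesssim H^2\qquad(1\le k\le n+2).
$$
For $T>2$, take $\chi\in C_c^\infty(0,T)$ equal to $1$ on $[1,T-1]$, with derivative bounds independent of $T$. For $w=\chi\,\partial_tu$,
$$(\Box+m)w=-\chi b\,\partial_t^2u+2\chi'\partial_t^2u+\chi''\partial_tu .$$
Hence (3.2) gives $\int_0^\infty\|\partial_tu\|^2dt\lesssim H^2$.

The quantity $M=\langle u,\partial_tu\rangle+\frac12\|\sqrt b\,u\|^2$ satisfies
$$M'+\|\nabla u\|^2+m\|u\|^2=\|\partial_tu\|^2,$$
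and $M\ge-CE$ by (3.1). Therefore $\int_0^\infty E\,dt\lesssim H^2$. Since $E$ is nonincreasing, $(1+t)E(t)\lesssim H^2$.

For general $\mathbf u\in D(\mathcal A)$ and $0<\delta\le1$, put
$$\mathbf u_\delta=\int\phi(s)\,e^{\delta s\mathcal A}\mathbf u\,ds,\qquad\phi\in C_c^\infty(0,1),\quad\int\phi=1.$$
Then $\|\mathbf u-\mathbf u_\delta\|_{H^1\times L^2}\lesssim\delta\|\mathbf u\|_{D(\mathcal A)}$. Integration by parts in $s$ gives $\|\mathbf u_\delta\|_{D(\mathcal A^{n+1})}\lesssim\delta^{-n}\|\mathbf u\|_{D(\mathcal A)}$. Thus
$$E(t)\lesssim\big(\delta^2+(1+t)^{-1}\delta^{-2n}\big)\|\mathbf u\|_{D(\mathcal A)}^2 .$$
Choosing $\delta^{2n+2}=(1+t)^{-1}$ proves (1.4) with $\gamma=1/(n+1)$.

Conversely, suppose $b$ is not thick. Fix $T$ and a nonzero undamped solution $\bar u$ with $C_c^\infty$ data. After a spatial translation of $\bar u$, the quantity $\int_0^T\|b\,\partial_t\bar u\|\,dt$ is arbitrarily small. By the energy inequality, the damped solution with the same data is then arbitrarily close to $\bar u$ in energy at time $T$. The energy of $\bar u$ is constant, so (1.4) fails for large $T$. ∎

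## 4. Proof of Theorem C

The function $b_-$ is Lipschitz and thick. So Lemma 2 applies componentwise, with $b=b_-$ and $m=n=0$.

Put $\sigma=\lfloor d/2\rfloor+1$ and $K=\sigma+7=L-1$. We use the Sobolev product estimate
$$
\|fg\|\lesssim\|f\|_{H^i}\|g\|_{H^j}\qquad(i,j\ge0,\ i+j\ge\sigma).\tag{4.1}
$$

We also use the standard local theory [K, HKM]. There are $\delta_0,t_0>0$ such that, for every integer $s\ge L$, data in $H^s\times H^{s-1}$ with $H^L\times H^{L-1}$ norm less than $\delta_0$ have a unique solution in $\bigcap_{j=0}^sC^j([0,t_0];H^{s-j})$. This solution depends continuously on the data. It therefore suffices to prove (1.5) for $H^\infty$ solutions on $[0,T]$, with constants independent of $T$.

### 4.1. Estimates at a fixed time

Let $\partial^\gamma$ denote space-time derivatives, and set $v_k=\partial_t^ku$. Define
$$
e_k^2=\|v_{k+1}\|^2+\|\nabla v_k\|^2,\qquad D_k=\langle Bv_k,v_k\rangle,
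$$
$$
z_n=\sum_{1\le|\gamma|\le n}\|\partial^\gamma v_1\|,\qquad S=\sum_{|\gamma|\le L}\|\partial^\gamma u\| .
$$
The equation and (4.1) give $S(0)\lesssim\varepsilon$. We make the bootstrap assumption $S\le\delta$ on $[0,T]$, for a small constant $\delta$.

For the energy estimates we differentiate only in time, so there are no commutators with $B$:
$$
\Box v_k+Bv_{k+1}=F_k:=\partial_t^kN[u,u].\tag{4.2}
$$
For $k\ge1$,
$$F_k=2N[u,v_k]+R_k,\qquad R_k=\sum_{j=1}^{k-1}\binom kjN[v_j,v_{k-j}].$$

**Lemma 3.** *If $\delta$ is small, then for $1\le n\le K$:*

*(a) $z_n\approx\sum_{k=1}^ne_k\approx\|(\nabla v_1,v_2)\|_{H^{n-1}}$.*

*(b) $\|\nabla^2u\|_{H^{n-1}}\lesssim\|v_1\|+z_n$.*

*(c) $\|R_n\|\lesssim z_{\sigma+1}z_n$.*

*(d) If $n<K$, then $\|F_n\|\lesssim(e_0+z_{\sigma+1})z_{n+1}$.*

*Proof.* (a) The case $n=1$ is clear. Let $n\ge2$ and $|\gamma|=n-2$. Each term of $\partial^\gamma N[u,v_1]$ is a derivative of $u$ of order $p\ge1$ times a derivative of $v_1$ of order $q\ge1$, with $p+q=n+1$. Use (4.1) with $i=L-p$ and $j=n-q$. By (4.2),
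$$\|\partial^\gamma\Box v_1\|\lesssim z_{n-1}+\delta z_n .$$
Hence the numbers $y_j=\||\nabla|^j\partial_t^{n-j}v_1\|$, $0\le j\le n$, satisfy $|y_{j+2}-y_j|\lesssim z_{n-1}+\delta z_n$. After absorbing $\delta z_n$,
$$
z_n\lesssim y_0+y_1+z_{n-1},\qquad z_n\lesssim y_{n-1}+y_n+z_{n-1}.
$$
Here $y_0+y_1\approx e_n$ and $y_{n-1}+y_n\lesssim\|(\nabla v_1,v_2)\|_{H^{n-1}}$. Induction gives both upper bounds for $z_n$. The lower bounds are immediate.

(b) Use $\Delta u=v_2+Bv_1-N[u,u]$. By (4.1), $\|N[u,u]\|_{H^{n-1}}\lesssim\delta\|\nabla^2u\|_{H^{n-1}}$, and this term is absorbed.

(c) Each term of $R_n$ is a product of two derivatives of $v_1$, of orders $p,q\ge1$ with $p+q=n+1$. If $q\le\sigma+1$, use (4.1) with $i=n-p$ and $j=\sigma+1-q$.

Otherwise, bound the term by $Cz_{p+\sigma}z_q$. Both indices lie in $[\sigma+1,n]$, and their sum is $n+\sigma+1$. By (a) and interpolation of Sobolev norms, $z_{p+\sigma}z_q\lesssim z_{\sigma+1}z_n$.

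(d) By (b), $\|\nabla u\|_{W^{1,\infty}}\lesssim e_0+z_{\sigma+1}$. Thus $\|N[u,v_n]\|\lesssim(e_0+z_{\sigma+1})z_{n+1}$. Now add (c). ∎

### 4.2. Weighted energies

Because (3.2) loses derivatives, we give the highest energies no time weight. Let $\rho=1+\kappa t$, where $0<\kappa\le1$ will be chosen later. Define
$$
\alpha_0=1,\qquad\alpha_k=\min\Big\{3,\Big\lfloor\frac{K-k}2\Big\rfloor\Big\}\quad(1\le k\le K).
$$
Thus $\alpha_k=3$ for $1\le k\le\sigma+1$, and $\alpha_k\ge1$ exactly when $k\le K-2$. With suprema and integrals over $[0,T]$, put
$$
X^2=\sum_{k=0}^K\Big(\sup\rho^{\alpha_k}e_k^2+\int\rho^{\alpha_k}D_{k+1}\Big),\qquad Y^2=\sum_{k=0}^{K-2}\int\rho^{\alpha_k-1}e_k^2,
$$
$$
P^2=\sup\big(\|u\|^2+\rho^2\|v_1\|^2\big).
$$
Until $\kappa$ is fixed, implicit constants are independent of it. Lemma 3(a) gives
$$
z_n\lesssim X\rho^{-\alpha_n/2},\qquad\int z_{\sigma+1}\lesssim\kappa^{-1}X,\qquad\int(e_0+z_{\sigma+1})^2\lesssim Y^2 .\tag{4.3}
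$$

**Step 1: energy identities.** The trilinear form
$$\mathcal T(f,g,h)=-\langle N[g,h],f\rangle=N^{ijk}_{pqr}\int\partial_pf^i\,\partial_qg^j\,\partial_rh^k\,dx$$
is symmetric. As in [W], use the modified energies
$$
\mathcal E_0=\tfrac12e_0^2+\tfrac13\mathcal T(u,u,u),\qquad\mathcal E_k=\tfrac12e_k^2+\mathcal T(u,v_k,v_k)\quad(k\ge1).
$$
For small $\delta$ we have $\mathcal E_k\approx e_k^2$. Pairing (4.2) with $v_{k+1}$ gives $\mathcal E_0'+D_1=0$. For $k\ge1$ it gives
$$
\mathcal E_k'+D_{k+1}=\mathcal T(v_1,v_k,v_k)+\langle R_k,v_{k+1}\rangle\lesssim z_{\sigma+1}z_k^2,
$$
where we used $\|\nabla v_1\|_\infty\lesssim z_{\sigma+1}$ and Lemma 3(c). Multiply by $\rho^{\alpha_k}$, integrate, and use (4.3). Since $\alpha_{K-1}=\alpha_K=0$, we obtain
$$
X^2\lesssim\varepsilon^2+\kappa Y^2+\kappa^{-1}X^3.\tag{4.4}
$$

**Step 2: the kinetic part of $Y$.** Fix $0\le k\le K-2$ and put $\beta=\alpha_k-1$. The definition of the weights gives
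$$0\le\beta\le\min(\alpha_k,\alpha_{k+1},\alpha_{k+2}).$$
Let $\chi$ be the cutoff used in Section 3, with $\chi=0$ if $T\le2$. Let $J$ be the set of points of $[0,T]$ within distance $1$ of an endpoint. The function $\psi=\chi\rho^{\beta/2}$ satisfies
$$|\psi'|+|\psi''|\lesssim(1_J+\kappa/\rho)\rho^{\beta/2}.$$
Apply (3.2) to $w=\psi v_{k+1}$, for which
$$\Box w=\psi(F_{k+1}-Bv_{k+2})+2\psi'v_{k+2}+\psi''v_{k+1}.$$
Since $\|Bv_{k+2}\|^2\lesssim D_{k+2}$, this gives
$$
\int\rho^\beta\|v_{k+1}\|^2\lesssim\int\rho^\beta\big(D_{k+1}+D_{k+2}+\|F_{k+1}\|^2\big)+\int\big(1_J+\kappa^2\rho^{-2}\big)\rho^\beta\big(e_k^2+e_{k+1}^2\big).
$$
The terms containing $D$ are $O(X^2)$. So is the last integral, because $\int(1_J+\kappa^2\rho^{-2})\le3$. By Lemma 3(d) and (4.3), the term containing $F_{k+1}$ is $O(X^2Y^2)$. Hence
$$
\int\rho^\beta\|v_{k+1}\|^2\lesssim X^2+X^2Y^2.\tag{4.5}
$$

**Step 3: the gradient part of $Y$.** Keep the same $k$ and $\beta$, and set $M_k=\langle v_k,v_{k+1}\rangle+\frac12D_k$. By (4.2),
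$$
M_k'+\|\nabla v_k\|^2=\|v_{k+1}\|^2+\langle F_k,v_k\rangle.\tag{4.6}
$$
By (3.1), for some $c>0$,
$$c\|v_k\|^2-Ce_k^2\le M_k\le C(D_k+e_k^2).$$

For $k=0$, we have $|\langle F_0,u\rangle|\lesssim\delta\|\nabla u\|^2$. For $k\ge1$,
$$
|\langle F_k,v_k\rangle|\le2|\mathcal T(u,v_k,v_k)|+\|R_k\|\|v_k\|\lesssim\delta\|\nabla v_k\|^2+z_{\sigma+1}z_k^2 .
$$
Here we used $R_1=0$, and $\|v_k\|\le z_k$ for $k\ge2$. The terms with $\delta$ are absorbed in the left side of (4.6).

Multiply (4.6) by $\rho^\beta$ and integrate. For $k=0$ the weight is constant. For $k\ge1$ we have $\beta-1\le1\le\alpha_{k-1}$, so
$$\int(\rho^\beta)'M_k\lesssim\kappa\int\rho^{\beta-1}(D_k+e_k^2)\lesssim X^2+\kappa Y^2 .$$
This controls both $\sup\rho^\beta\|v_k\|^2$ and $\int\rho^\beta\|\nabla v_k\|^2$. Summing over $k$ and using (4.3) and (4.5), we find
$$
P^2+Y^2\lesssim\varepsilon^2+X^2+\kappa Y^2+\kappa^{-1}X^3+X^2Y^2.\tag{4.7}
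$$

**Step 4: conclusion.** Insert (4.4) into (4.7), and fix $\kappa$ small enough to absorb $\kappa Y^2$. Then $Z=X+Y+P$ satisfies
$$Z^2\lesssim\varepsilon^2+Z^3+Z^4.$$
Lemma 3 also gives $S\lesssim\|u\|+e_0+z_K\lesssim Z$. The quantity $Z$ is continuous in $T$, and it is $O(\varepsilon)$ at $T=0$. For small $\varepsilon$, a continuity argument therefore gives $Z\lesssim\varepsilon$ and $S\le\delta/2$ throughout the interval of existence.

The solution is thus global. The bounds on $S$, $X$ and $P$, together with Lemma 3(b) for $n=1$, give (1.5). ∎

## 5. Proof of Theorem D

Write $x=(x_1,x')$; for $d=1$ the variable $x'$ is absent. Translating the data is equivalent to translating $B$. Since $b_+$ is bounded and not thick, a translation makes $\int_\Omega|B|^2$ arbitrarily small on any given bounded set $\Omega$.

### 5.1. Blow-up

Fix a nonzero $0\le\varphi\in C_c^\infty(\{|x|<1\})$. For $A,W\ge1$, set
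$$
u_0=0,\qquad u_1=-AW^{-2}\varphi(x_1,x'/W)\,(1,0,\dots,0),\qquad T=W^2 .
$$
Then $\|u_1\|_{H^s}\le C_sAW^{(d-5)/2}$. For fixed $A$, this tends to zero as $W\to\infty$.

Suppose $u$ is a $C^2$ solution on $[0,T]\times\mathbb R^d$. On each compact set it satisfies $|\Box u|\le C|\partial u|$. The energy inequality on backward light cones shows that $u(t)$ is supported in the set $\Omega_t$ of points within distance $t$ of $\{|x_1|\le1,\ |x'|\le W\}$.

On $\Omega_t$ we have $r:=t+1-x_1\ge0$ and $|x'|\le W+\sqrt{2tr}$. Since $t\le W^2$,
$$
\int_{\Omega_t}e^{x_1-t}\,dx\lesssim W^{d-1}\int_0^\infty e^{-r}(1+\sqrt{2r})^{d-1}dr\lesssim W^{d-1}.\tag{5.1}
$$
Define
$$
G=-\sum_i\int e^{x_1-t}u^i\,dx,\qquad H=\sum_i\int e^{x_1-t}(Bu)^i\,dx,\qquad Q=\int e^{x_1-t}|\partial_1u|^2\,dx .
$$
Multiply (1.1) by $-e^{x_1}$, integrate, and sum over the components. This gives
$$
G''+2G'=Q+H'+H,\qquad G(0)=H(0)=0,\qquad G'(0)=c_0AW^{d-3},\tag{5.2}
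$$
where $c_0=\int e^{x_1}\varphi>0$.

The identity $\int e^{x_1}|u|^2=-2\int e^{x_1}u\cdot\partial_1u$ implies $\int e^{x_1-t}|u|^2\le4Q$. Put $\eta^2=\int_{\Omega_T}|B|^2$. By (5.1), and since $e^{x_1-t}\le e$ on $\Omega_t$,
$$|G|\lesssim W^{(d-1)/2}\sqrt Q,\qquad|H|\lesssim\eta\sqrt Q .$$

Let $\theta=(1-t/T)^4$, so that $|\theta'|+|\theta''|\lesssim\sqrt\theta/T$. Multiply (5.2) by $\theta$ and integrate by parts:
$$
\begin{aligned}
c_0AW^{d-3}+\int_0^T\theta Q&=\int_0^T\big[(\theta''-2\theta')G+(\theta'-\theta)H\big]\\
&\le C\int_0^T\big(W^{(d-1)/2}T^{-1}+\eta\big)\sqrt{\theta Q}\\
&\le\int_0^T\theta Q+C_1\big(W^{d-3}+\eta^2W^2\big).
\end{aligned}
$$
The constant $C_1$ depends only on $d$ and $\ell$. Choose $A>2C_1/c_0$, and then $W$ so large that the data have norm less than $\varepsilon$. Finally, translate so that $\eta^2W^2\le W^{d-3}$. This is a contradiction, and (i) follows. ∎

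### 5.2. Instability whenever the null condition fails

*A plane wave that breaks.* After a rotation, the symmetric tensor $N^{ijk}_{111}$ is nonzero. Let $\zeta\in\mathbb R^\ell$ maximize its cubic form on the unit sphere. Then $N^{ijk}_{111}\zeta_j\zeta_k=\mu\zeta_i$ with $\mu>0$. Hence $\bar u=\phi(t,x_1)\zeta$ solves the undamped system whenever
$$\partial_t^2\phi=c(\partial_1\phi)^2\,\partial_1^2\phi,\qquad c(p)=\sqrt{1+2\mu p}.$$
This holds, in particular, for solutions of $\partial_t\phi+\int_0^{\partial_1\phi}c(p)\,dp=0$.

Take $\phi(0,\cdot)=\alpha\varphi$, with $0\ne\varphi\in C_c^\infty(-1,1)$ and $\alpha>0$ small. The function $\partial_1\phi$ is constant on the characteristics $x_1=y+t\,c(\alpha\varphi'(y))$. The solution is smooth until the time
$$T=\Big(\max_y\big[-\partial_y\,c(\alpha\varphi'(y))\big]\Big)^{-1}\approx\alpha^{-1}.$$
Along the characteristic from a maximizing $y$, we have $|\partial_1^2\phi|\to\infty$ as $t\to T$. This characteristic ends at $x_1=X=T+O(1)$. Throughout, $|\nabla\bar u|\lesssim\alpha$.

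*Localization.* Let $c_*=1+C_2\alpha$, with $C_2$ a large constant, and consider the cone
$$\Gamma=\{0\le t<T,\ |x-(X,0)|<c_*(T-t)\}.$$
It contains the above characteristic, placed at $x'=0$. On the part of its base where $|x_1|\le1$,
$$|x'|^2\le(c_*T)^2-(X-1)^2\lesssim\alpha^{-1}.$$
The data of $\bar u$ vanish for $|x_1|\ge1$. We can therefore cut them off at $|x'|\approx\alpha^{-1/2}$ without changing them on the base of $\Gamma$. The resulting $C_c^\infty$ data have $H^s\times H^s$ norm $O(\alpha^{(5-d)/4})$. Fix $\alpha$ so that this norm is less than $\varepsilon$.

*Comparison.* Take translates $B_n$ of $B$ that tend to zero in $L^2$ on the base of $\Gamma$. Suppose that for each $n$ these data have a global $C^2$ solution $u_n$, with damping $B_n$ and $|\nabla^2u_n|\le\Lambda$. Then $w=u_n-\bar u$ has zero data on the base, and
$$
\Box w^i-2N^{ijk}_{pqr}\,\partial_r\bar u^k\,\partial_p\partial_qw^j=2N^{ijk}_{pqr}\,\partial_p\partial_qu_n^j\,\partial_rw^k-(B_n\partial_tw)^i-(B_n\partial_t\bar u)^i .
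$$
The operator on the left is symmetric, with propagation speed at most $1+O(\alpha)$. This is less than $c_*$ if $C_2$ is large. The coefficients of $\partial w$ on the right are bounded uniformly in $n$.

For each $T'<T$, the energy inequality on $\Gamma\cap\{t\le T'\}$ and Gronwall's lemma therefore give $\partial u_n\to\partial\bar u$ in $L^2$ on that set. It follows that $|\nabla^2\bar u|\le\Lambda$ in $\Gamma$. This contradicts the blow-up along the characteristic. Some translate of the data thus has the property claimed in (ii). ∎

## References

- [BJ] N. Burq, R. Joly, *Exponential decay for the damped wave equation in unbounded domains*, Commun. Contemp. Math. 18 (2016).
- [CLL] L. Chen, H. Liu, H. Liu, *Observable sets for the Schrödinger equation with potential $|x|$*, arXiv:2610.09850.
- [GK] W. Green, P. Kleinhenz, *Observability of Schrödinger equations in Euclidean space*, arXiv:2604.11695.
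- [GOR] K. Gröchenig, J. Ortega-Cerdà, J. L. Romero, *Deformation of Gabor systems*, Adv. Math. 277 (2015).
- [HKM] T. Hughes, T. Kato, J. Marsden, *Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity*, Arch. Rational Mech. Anal. 63 (1977).
- [HWW] S. Huang, G. Wang, M. Wang, *Observable sets, potentials and Schrödinger equations*, Comm. Math. Phys. 395 (2022).
- [I] R. Ikehata, *Fast decay of solutions for linear wave equations with dissipation localized near infinity in an exterior domain*, J. Differential Equations 188 (2003).
- [J] F. John, *Blow-up for quasi-linear wave equations in three space dimensions*, Comm. Pure Appl. Math. 34 (1981).
- [K] T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).
- [LY] K. Le Balc'h, J. Yu, *Application of uncertainty principles for decaying densities to the observability of the Schrödinger equation*, arXiv:2602.18371.
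- [M] A. Matsumura, *Global existence and asymptotics of the solutions of the second-order quasilinear hyperbolic equations with the first-order dissipation*, Publ. RIMS 13 (1977).
- [Mi] L. Miller, *Controllability cost of conservative systems: resolvent condition and transmutation*, J. Funct. Anal. 218 (2005).
- [MP] J. Martin, K. Pravda-Starov, *Geometric conditions for the exact controllability of fractional free and harmonic Schrödinger equations*, J. Evol. Equ. 21 (2021).
- [N] M. Nakao, *Energy decay for the linear and semilinear wave equations in exterior domains with some localized dissipations*, Math. Z. 238 (2001).
- [S] Y. Sugiyama, *Global existence for the 1D compressible Euler equations with time-decaying damping and spatial perturbations*, arXiv:2611.24337.
- [Si] T. Sideris, *Formation of singularities in solutions to nonlinear hyperbolic equations*, Arch. Rational Mech. Anal. 86 (1984).
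- [T] M. Täufer, *Controllability of the Schrödinger equation on unbounded domains without geometric control condition*, ESAIM Control Optim. Calc. Var. 29 (2023), 59.
- [W] T. Watanabe, *Global existence and decay estimates for quasilinear wave equations with nonuniform dissipative term*, arXiv:1311.6573.
- [Wu] J. Wunsch, *Periodic damping gives polynomial energy decay*, Math. Res. Lett. 24 (2017); arXiv:1511.06144.
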